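\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\covol}{covol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Measure rigidity conjecture}
\numberwithin{equation}{section}

\title[A counterexample to measure rigidity]{A counterexample to the measure rigidity conjecture for higher rank diagonal actions}
\author{Claude}
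\date{Autonomous unpublished manuscript}
\subjclass{37A17; 22E40, 37B05, 37C85}
\keywords{Homogeneous dynamics, measure rigidity, Cartan actions, minimal sets, symplectic lattices}

\begin{document}

\begin{abstract}
A conjecture of Katok, Spatzier and Margulis predicts that an ergodic measure for a diagonal action of higher rank on a homogeneous space is homogeneous, unless it has an algebraic factor of rank one. We show that the conjecture is false. For every $m\ge2$ we construct a compact minimal set for the full diagonal subgroup acting on $\Sp_{2m}(\R)/\Sp_{2m}(\Z)$ whose invariant measures vanish on all orbits of all proper closed subgroups. We do the same for the full diagonal subgroup of $\SL_{2m}(\R)$ and a lattice of unitary type. The points of the minimal set come from explicit series attached to step functions over an irrational rotation, and the diagonal group acts by moving the discontinuities along their orbits.
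\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basics of measure rigidity}
Let $G$ be one of the groups $\SL_n(\R)$ or $\Sp_{2m}(\R)$, and let $\Gamma\subset G$ be a lattice. A probability measure on $G/\Gamma$ is called \textsl{homogeneous} if it is the $L$-invariant measure on a closed orbit $Lx$ of a closed subgroup $L\subset G$. By Ratner's theorem \cite{Rat}, all ergodic measures of unipotent flows are homogeneous. One-parameter diagonal flows, in contrast, have an abundance of ergodic measures with fractal support.

Now let $A\subset G$ be the group of all diagonal matrices with positive entries, and suppose that $\dim A\ge2$. Following Furstenberg's work \cite{F} on multiplication by $2$ and $3$ on the circle, one expects the action of $A$ to be rigid. An example of Rees, see \cite[\S5]{LW}, shows that an exception has to be made: a closed orbit of a subgroup may fiber over a smaller homogeneous space on which $A$ acts through a one-parameter group. Katok and Spatzier \cite{KS} and Margulis \cite[\S1]{Mar} conjectured that there are no other exceptions. In our setting the conjecture reads as follows.

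\begin{conjecture}
Let $\mu$ be an $A$-invariant ergodic probability measure on $G/\Gamma$. Then either $\mu$ is homogeneous, or it has an algebraic factor of rank one. The latter means that $\mu$ is supported on a closed orbit $Lx$ of a closed connected subgroup $L\supset A$, and that there is a continuous epimorphism $\varphi$ of $L$ onto a Lie group such that $\varphi(A)$ is one-dimensional and the stabilizer $L_x$ has closed image.
\end{conjecture}

The results in this direction assume that some element of $A$ has positive entropy; see \cite{KS,EK,Lin,EKL,EL}. Their applications include arithmetic quantum unique ergodicity \cite{Lin} and the theorem that the exceptions to Littlewood's conjecture have Hausdorff dimension zero \cite{EKL}.

\subsection{Exceptional orbits and exceptional measures}
The companion conjecture on orbit closures is known to fail. Maucourant \cite{Mau} found counterexamples for non-maximal diagonal groups, and Shapira \cite{Sh} and Tomanov \cite{T} found unbounded counterexamples for maximal ones. Very recently Wang and Wei \cite[Theorem A]{WW} constructed, for every $m\ge2$, a bounded $A$-orbit in $\Sp_{2m}(\R)/\Sp_{2m}(\Z)$ whose closure cannot be covered by countably many orbits of proper closed subgroups. These results do not decide the measure rigidity conjecture, since the invariant measures and the minimal subsets of an irregular orbit closure may all be of the expected kind.

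Our main result produces irregular minimal sets and irregular measures.

\begin{theorem}\label{main}
Let $m\ge2$, and let either
\begin{itemize}
\item[\rm(a)] $G=\Sp_{2m}(\R)$ and $\Gamma$ be any lattice commensurable with $\Sp_{2m}(\Z)$, or
\item[\rm(b)] $G=\SL_{2m}(\R)$ and $\Gamma$ be the non-uniform arithmetic lattice defined in \S\ref{completion}, which is a special unitary group over $\Z\big[\frac{1+\sqrt5}2\big]$.
\end{itemize}
Then there exists a non-empty compact $A$-minimal set $Y\subset G/\Gamma$ such that
\begin{itemize}
\item[\rm(i)] $A$ acts freely on $Y$;
\item[\rm(ii)] $\mu(Lx)=0$ for every $A$-invariant Borel probability measure $\mu$ on $Y$, every proper closed subgroup $L\subset G$ and every $x\in G/\Gamma$.
\end{itemize}
In particular, the measure rigidity conjecture is false for $G/\Gamma$.
\end{theorem}

Let us explain the last assertion. Since $Y$ is compact and $A$ is abelian, $Y$ carries an ergodic invariant probability measure $\mu$. By (ii), only $L=G$ can occur in either alternative of the conjecture. But $\mu$ is not the Haar measure, since $G/\Gamma$ is not compact. And since $G$ is simple, the image of $A$ in a quotient of $G$ has dimension $0$ or $\dim A\ge2$.

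It also follows from (ii) that $Y$ cannot be covered by countably many orbits of proper closed subgroups. Thus every point of $Y$ satisfies the conclusion of \cite[Theorem A]{WW}, and in addition is uniformly recurrent. We stress that the lattice in (b) is not $\SL_{2m}(\Z)$, and that the theorem has no bearing on Littlewood's conjecture.

\subsection{A scheme of proof via step functions over a rotation}\label{scheme}
Fix an irrational number $\theta$, and put
\[
n=2m,\qquad a=\frac{3+\sqrt5}2,\qquad \cO=\Z[a].
\]
The ring $\cO$ has an automorphism $c\mapsto\bar c$ with $\bar a=a^{-1}$, whose fixed ring is $\Z$.

Say that $z=(z_1,\dots,z_n)\in(\R/2\Z)^n$ is \textsl{generic} if the points
\begin{equation}\label{points}
z_i+k\theta,\qquad 1\le i\le n,\quad k\in\Z,
\end{equation}
are pairwise distinct modulo $1$. For generic $z$, let $\cF_z$ be the group of integer-valued step functions on $\R/\Z$ whose finitely many discontinuities are among the points \eqref{points}. The values at the discontinuities are ignored. Since $n$ is even, the function
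\[
s(x)=s_z(x):=\prod_{i=1}^n\sgn\sin\pi(x-z_i)
\]
belongs to $\cF_z$. It changes sign exactly at $z_1,\dots,z_n$. Define an automorphism $U=U_z$ of $\cF_z$ by
\[
(Uf)(x):=s(x)f(x+\theta).
\]
Denote the jump of $f$ at $x$ and the sum of its one-sided limits by
\[
J_xf:=f(x+)-f(x-),\qquad S_xf:=f(x+)+f(x-),
\]
and for $1\le i\le n$ put
\begin{equation}\label{defpq}
p_i(f):=\sum_{k\in\Z}a^{-k}J_{z_i}(U^kf),\qquad
q_i(f):=\sum_{k\in\Z}a^{k}S_{z_i}(U^kf).
\end{equation}
The whole construction rests on the following bilinear relation between these series.

\begin{proposition}\label{pairing}
Let $z$ be generic. The series \eqref{defpq} converge absolutely, and for all $f,g\in\cF_z$ one has
\[
h(f,g):=\sum_{i=1}^np_i(f)q_i(g)\in\cO\qquad\text{and}\qquad\overline{h(f,g)}=-h(g,f).
\]
\end{proposition}

We will use it in two parallel settings. In both of them $\R^{2r}=\R^r\times\R^r$ carries the symplectic form $\omega\big((p,q),(p',q')\big)=p\cdot q'-p'\cdot q$.

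\smallskip
\noindent\textsl{The symplectic case.} Here $r=m$ and $G_0=\Sp_{2m}(\R)$. The parameter space is
\[
T=\{z\in(\R/2\Z)^n: z_{m+i}=-\theta-z_i\text{ for }1\le i\le m\},
\]
and $\cE_z$ is the group of even functions in $\cF_z$.

\smallskip
\noindent\textsl{The linear case.} Here $r=n$, and $G_0=\GL_n(\R)$ acts on $\R^{2n}$ by $g(p,q)=(gp,{}^tg^{-1}q)$. The parameter space is $T=(\R/2\Z)^n$, and $\cE_z=\cF_z$.

\smallskip
In both cases $z_1,\dots,z_r$ identify $T$ with an $r$-dimensional torus, almost every point of which is generic. For generic $z\in T$ define
\[
v_z(f):=\big(p_1(f),\dots,p_r(f),q_1(f),\dots,q_r(f)\big),\qquad
\Lambda_z:=v_z(\cE_z)\subset\R^{2r}.
\]
Proposition \ref{pairing} will imply that $\Lambda_z$ is a lattice. Replacing $z_i$ by $z_i-2\theta$ will multiply this lattice by a diagonal matrix. In this way the diagonal group is made to act through translations of the compact space $T$.

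The proofs are elementary, but the formulas come from known geometric constructions. Sign cocycles over rotations go back to Veech \cite{V}; they describe linear flows on branched double covers of a torus. Sliding the branch points along the flow is the real rel deformation, see \cite{MW}. The series \eqref{defpq} are weighted intersection numbers with the rays issuing from the branch points. Proposition \ref{pairing} is modelled on the twisted period relations \cite{CM}; see \cite{MaW} for twisted homology of punctured tori. Lemma \ref{wall} below is a Picard--Lefschetz formula. Irrational planes in a branched cover of a torus also appear in Martelli's counterexample \cite{Mart} to the flat closing problem.

\subsection{The main dynamical results}
Consider one of the groups $\Sp_{2m}(\R)$, $\SL_n(\R)$ or $\GL_n(\R)$. For a root $\alpha$ of its diagonal subgroup, let $N_\alpha$ be the corresponding one-parameter unipotent subgroup. Say that a subset $Y$ of a homogeneous space \textsl{has root pairs} if for every root $\alpha$ there are sequences
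\begin{equation}\label{rootpairs}
y_k\in Y\ \text{ and }\ u_k\in N_\alpha\smallsetminus\{e\}\quad\text{with}\quad u_k\to e\ \text{ and }\ u_ky_k\in Y.
\end{equation}
For minimal sets, this property rules out all algebraic explanations.

\begin{theorem}\label{criterion}
Let $G=\Sp_{2m}(\R)$ or $\SL_n(\R)$ be realized as the group of real points of a $\Q$-group $\mathbf G$, and let $\Gamma$ be commensurable with $\mathbf G(\Z)$. If a compact $A$-minimal set $Y\subset G/\Gamma$ has root pairs, then it satisfies {\rm(i)} and {\rm(ii)} of Theorem \ref{main}.
\end{theorem}

In the two settings of \S\ref{scheme}, let $A_0\subset G_0$ be the group of matrices $\diag(t_1,\dots,t_r,t_1^{-1},\dots,t_r^{-1})$ with all $t_i>0$. Let $M\subset G_0$ be the finite group of such matrices with all $t_i=\pm1$.

\begin{theorem}\label{family}
In both the symplectic and the linear case, the groups $\Lambda_z$ with $z\in T$ generic are lattices in $\R^{2r}$ on which $\omega$ takes integer values. They lie in a single $G_0$-orbit $X_0\cong G_0/\Gamma_0$. The closure $Y_0$ of $\bigcup_zA_0M\Lambda_z$ in $X_0$ is compact, is minimal under $A_0M$, and has root pairs.
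\end{theorem}

We prove Theorem \ref{criterion} in \S\ref{dyn}. In \S\ref{construction} we prove Proposition \ref{pairing} and Theorem \ref{family}, and then deduce Theorem \ref{main}. Some questions left open are collected in \S\ref{open}.

\section{Minimal sets with root pairs}\label{dyn}

\subsection{Orbits of proper subgroups}
Let $G$, $\Gamma$ and $Y$ be as in Theorem \ref{criterion}. We begin with closed orbits.

\begin{lemma}\label{closed}
If $Y$ is contained in a closed orbit of a closed subgroup $H\subset G$, then $H=G$.
\end{lemma}

\begin{proof}
We claim that if $g_k\to e$ and both $y_k$ and $g_ky_k$ lie in $Y$, then $g_k\in H$ for all large $k$. Otherwise, passing to a subsequence, we may assume that $g_k\notin H$ for all $k$ and that $y_k\to y\in Y$. Since $Hy$ is closed, the map $H/H_y\to Hy$ is a homeomorphism. Hence $y_k=h_ky$ and $g_ky_k=h'_ky$, where $h_k,h'_k\in H$ tend to $e$. The elements $(h'_k)^{-1}g_kh_k$ fix $y$ and tend to $e$, so they are eventually trivial. This contradicts $g_k\notin H$ and proves the claim.

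The claim shows that $H$ contains a neighborhood of $e$ in $A$, and hence all of $A$. By \eqref{rootpairs}, it also shows that $H$ contains a non-trivial element of every $N_\alpha$. The $A$-conjugates of this element generate $N_\alpha$, and the groups $N_\alpha$ generate $G$.
\end{proof}

Arbitrary orbits are reduced to closed ones by the standard recurrence argument behind the Borel density theorem.

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $b\in A$ fixes a point of $Y$. Its set of fixed points is closed and $A$-invariant, so $b$ fixes all of $Y$. With $y_k,u_k$ as in \eqref{rootpairs}, the elements $u_k^{-1}bu_kb^{-1}$ fix $y_k$ and tend to $e$. Since $Y$ is compact, they are eventually trivial. Thus $\alpha(b)=1$ for every root $\alpha$, and $b=e$. This proves (i).

For (ii), suppose that $L$ is a closed subgroup and $\mu(Lx)>0$. We have to show that $L=G$. There is a point $x'\in Lx$ such that $\mu(Cx')>0$ for every compact neighborhood $C$ of $e$ in $L$. Fix a small $C$. For all $b\in A$ close to $e$ the sets $bCx'$ and $Cx'$ intersect, because $\mu(bCx'\cap Cx')\to\mu(Cx')$ as $b\to e$. As the stabilizer of $x'$ in $G$ is discrete, this gives $b\in CC^{-1}$. Therefore $A\subset L$, and the restriction of $\mu$ to $Lx$ defines a finite non-zero $A$-invariant measure $\nu$ on $L/L_x$.

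Write $x=g\Gamma$. Let $\mathbf H$ be the Zariski closure of $g^{-1}L_xg\subset\Gamma$, and put $H=g\mathbf H(\R)g^{-1}$. The identity component $\mathbf H^\circ$ has a Zariski dense set of integer points. It is therefore defined over $\Q$ and has no non-trivial $\Q$-characters. By the theorem of Borel and Harish-Chandra \cite{BH}, $\mathbf H^\circ(\Z)$ is a lattice in $\mathbf H^\circ(\R)$. So the orbit $Hx$ has finite volume, and hence is closed \cite[Theorem 1.13]{Rag}.

Push $\nu$ forward to $G/H$. By Chevalley's theorem, $G/H$ injects equivariantly into the projective space of a rational representation of $G$. In a suitable basis $A$ acts there by diagonal matrices with positive entries, and a recurrent point of such a projective transformation is fixed. Applying the Poincar\'e recurrence theorem to a countable dense subset of $A$, we see that almost every point of $G/H$ is fixed by $A$. Hence there is $l\in L$ with $lx\in Y$ and $A\subset lHl^{-1}$. Then $Y=\overline{Alx}$ is contained in the closed orbit $(lHl^{-1})lx$, and Lemma \ref{closed} gives $H=G$.

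Finally, $L_x$ normalizes $\Lie(L)$, and therefore so does $H=G$. Thus $\Lie(L)$ is a non-zero ideal in the simple algebra $\Lie(G)$, and $L=G$.
\end{proof}

\subsection{Finite covers}
The next lemma removes the group $M$ and allows us to change the lattice.

\begin{lemma}\label{cover}
Let $\Gamma_0\subset G_0$ be discrete, and let $Y_0\subset G_0/\Gamma_0$ be a compact $A_0M$-minimal set with root pairs. Then for any normal subgroup $\Gamma_1\subset\Gamma_0$ of finite index, $G_0/\Gamma_1$ contains a compact $A_0$-minimal set with root pairs. Its translates by $M$ have the same properties.
\end{lemma}

\begin{proof}
The finite group $F=M\times\Gamma_0/\Gamma_1$ acts on $G_0/\Gamma_1$ and commutes with $A_0$. The preimage $Y_1$ of $Y_0$ is compact, is minimal under $A_0\times F$, and has root pairs. Let $Y\subset Y_1$ be $A_0$-minimal. Then $Y_1$ is the union of the finitely many compact sets $\phi Y$, $\phi\in F$, any two of which are equal or disjoint. So if $y_k,u_k$ are as in \eqref{rootpairs} for $Y_1$, then for large $k$ the points $y_k$ and $u_ky_k$ lie in the same set $\phi_kY$.

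An element of $F$ takes a pair $(y,uy)$ with $u\in N_\alpha$ to a pair of the form $(y',u^{\pm1}y')$. Applying $\phi_k^{-1}$, we see that $Y$ has root pairs. The same observation proves the last assertion.
\end{proof}

\section{Lattices of step functions}\label{construction}

\subsection{The pairing}
Let $z\in(\R/2\Z)^n$ be generic, and denote the coefficients in \eqref{defpq} by
\[
P_{i,k}(f):=J_{z_i}(U^kf),\qquad Q_{i,k}(f):=S_{z_i}(U^kf).
\]
They are integers of absolute value at most $2\sup|f|$. We have
\begin{equation}\label{iterate}
(U^kf)(x)=s^{(k)}(x)f(x+k\theta),
\end{equation}
where $s^{(k)}(x)$ is the product of the signs $s(x+l\theta)$ over $0\le l<k$ if $k\ge0$, and over $k\le l<0$ if $k<0$. Since $z$ is generic, $s^{(k)}$ is continuous at $z_i$ for $k\le0$, and changes sign at $z_i$ for $k\ge1$. Consequently
\begin{equation}\label{swap}
\big(P_{i,k}(f),Q_{i,k}(f)\big)=
\begin{cases}
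\pm\big(J_{z_i+k\theta}f,\ S_{z_i+k\theta}f\big)&\text{if }k\le0,\\
\pm\big(S_{z_i+k\theta}f,\ J_{z_i+k\theta}f\big)&\text{if }k\ge1.
\end{cases}
\end{equation}
Say that $f$ has \textsl{range} $K\ge1$ if it is continuous at all the points $z_i+k\theta$ with $|k|>K$. For such $f$,
\begin{equation}\label{support}
P_{i,k}(f)=0\ \text{ for }k<-K,\qquad Q_{i,k}(f)=0\ \text{ for }k>K.
\end{equation}

\begin{proof}[Proof of Proposition \ref{pairing}]
Absolute convergence follows from \eqref{support}. Let $f$ and $g$ have range $K$. Multiplying the series, we get
\begin{equation}\label{laurent}
h(f,g)=\sum_{j\in\Z}c_j(f,g)a^{-j},\qquad
c_j(f,g):=\sum_{i=1}^n\sum_{k\in\Z}P_{i,k+j}(f)Q_{i,k}(g).
\end{equation}
By \eqref{support}, each $c_j(f,g)$ is a finite sum of integers, and $c_j(f,g)=0$ for $j<-2K$.

Any two step functions $\phi,\psi$ satisfy $J_x\phi\cdot S_x\psi+S_x\phi\cdot J_x\psi=2J_x(\phi\psi)$. By \eqref{iterate}, the product of $U^kf$ and $U^kg$ is the function $x\mapsto(fg)(x+k\theta)$. Therefore
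\[
c_0(f,g)+c_0(g,f)=2\sum_{i=1}^n\sum_{k\in\Z}J_{z_i+k\theta}(fg)=0,
\]
because the last sum contains every jump of the periodic function $fg$ exactly once. Applying this to the pair $U^jf,g$ gives
\begin{equation}\label{skew}
c_j(f,g)=c_0(U^jf,g)=-c_0(g,U^jf)=-c_{-j}(g,f).
\end{equation}
In particular $c_j(f,g)=0$ for $j>2K$ as well. So \eqref{laurent} is a Laurent polynomial in the unit $a$ with integer coefficients, and $h(f,g)\in\cO$. The formula for $\overline{h(f,g)}$ follows from \eqref{skew}.
\end{proof}

In the symplectic case, write $i\mapsto i^*$ for the involution of $\{1,\dots,n\}$ which exchanges $i$ and $m+i$ for $i\le m$, so that $z_{i^*}=-\theta-z_i$. Put $(Rf)(x):=f(-x)$ and $\sigma_i:=s(z_i+)$. Note that $R$ preserves $\cF_z$.

\begin{lemma}\label{even}
In the symplectic case, for generic $z\in T$ and $f,g\in\cE_z$ one has
\begin{equation}\label{qp}
q_i(f)=-a\sigma_i\,p_{i^*}(f)\qquad(1\le i\le n)
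\end{equation}
and $h(f,g)=\omega\big(v_z(f),v_z(g)\big)$.
\end{lemma}

\begin{proof}
Since $n$ is even, $s(-\theta-x)=s(x)$. This implies $RUR=U^{-1}$ and $\sigma_{i^*}=-\sigma_i$. Also $S_{z_i}(U\phi)=\sigma_iJ_{z_i+\theta}\phi$ for any $\phi\in\cF_z$. Using $Rf=f$ and $-z_{i^*}=z_i+\theta$, we obtain
\[
P_{i^*,k}(f)=J_{z_{i^*}}(RU^{-k}f)=-J_{z_i+\theta}(U^{-k}f)=-\sigma_iQ_{i,1-k}(f).
\]
Multiplying by $a^{-k}$ and summing over $k$ gives \eqref{qp}. From \eqref{qp} for $i$ and for $i^*$ we get $p_{i^*}(f)q_{i^*}(g)=-q_i(f)p_i(g)$. Hence
\[
h(f,g)=\sum_{i=1}^m\big(p_i(f)q_i(g)-q_i(f)p_i(g)\big)=\omega\big(v_z(f),v_z(g)\big).\qedhere
\]
\end{proof}

From now on we treat the two cases together.

\begin{lemma}\label{lattice}
For generic $z\in T$, the group $\Lambda_z$ is a lattice in $\R^{2r}$, and $\omega(\Lambda_z,\Lambda_z)\subset\Z$.
\end{lemma}

\begin{proof}
In the linear case Proposition \ref{pairing} gives
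\[
\omega\big(v_z(f),v_z(g)\big)=h(f,g)-h(g,f)=h(f,g)+\overline{h(f,g)}\in\Z.
\]
In the symplectic case $h$ is skew-symmetric on $\cE_z$ by Lemma \ref{even}. So $\overline{h(f,g)}=-h(g,f)=h(f,g)$, and again $\omega\big(v_z(f),v_z(g)\big)\in\Z$.

Next we show that $\Lambda_z$ spans $\R^{2r}$. Let $e_1,\dots,e_{2r}$ be the standard basis, and fix $i\le r$. For $N\ge1$, let $f_N^\pm$ be the indicator function of an arc with endpoints $z_i$ and $z_i\pm N\theta$. By \eqref{swap}, as $N\to\infty$ the vector $v_z(f_N^-)$ equals $a^Ne_i+O(1)$ up to sign, and $v_z(f_N^+)$ equals $a^Ne_{r+i}+O(1)$ up to sign. This settles the linear case. In the symplectic case we use the even functions $f_N^\pm+Rf_N^\pm$. The discontinuities of $Rf_N^\pm$ lie on the orbit of $z_{i^*}$, and $i^*>r$, so $v_z(Rf_N^\pm)=O(1)$ and the same estimates hold.

Thus $\Lambda_z$ contains a lattice. It is contained in the $\omega$-dual of that lattice, so it is a lattice itself.
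\end{proof}

In the linear case we will also use the identity
\begin{equation}\label{E}
v_z(Uf)=Ev_z(f),\qquad\text{where }E(p,q):=(ap,a^{-1}q),
\end{equation}
which is immediate from \eqref{defpq}. It shows that $E\Lambda_z=\Lambda_z$. Note that in this case $G_0$ is exactly the centralizer of $E$ in $\Sp_{2n}(\R)$.

\subsection{The diagonal action}
For $1\le i\le r$, let $\tau_i$ be the translation of $T$ that replaces $z_i$ by $z_i-2\theta$. In the symplectic case it also replaces $z_{i^*}$ by $z_{i^*}+2\theta$. These translations preserve genericity, and all orbits of the group they generate are dense in $T$. Let $d_i\in A_0$ be the element with $t_i=a^{-2}$ and $t_j=1$ for $j\ne i$. The elements $d_1,\dots,d_r$ generate a cocompact subgroup of $A_0$.

\begin{lemma}\label{equivariance}
For generic $z\in T$ and $1\le i\le r$, one has $\Lambda_{\tau_iz}\in Md_i\Lambda_z$.
\end{lemma}

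\begin{proof}
First let $z\in(\R/2\Z)^n$ be any generic point, let $1\le i\le n$, and let $z'$ be obtained from $z$ by changing only $z_i$, to $z_i-2\theta$. We mark the objects attached to $z'$ with primes. The function
\[
\gamma(x):=\sgn\sin\pi(x-z_i)\cdot\sgn\sin\pi(x-z_i+\theta)
\]
belongs to $\cF_z=\cF_{z'}$, takes the values $\pm1$, and satisfies $s'(x)=\gamma(x)s(x)\gamma(x+\theta)$. Hence $(U')^k(\gamma f)=\gamma\,U^kf$ for all $k$.

If $j\ne i$, then $\gamma$ is continuous at $z_j$, and therefore
\[
\big(p'_j(\gamma f),q'_j(\gamma f)\big)=\gamma(z_j)\big(p_j(f),q_j(f)\big).
\]
For the index $i$, write
\[
(\gamma\,U^kf)(x)=\gamma(x)s(x)s(x+\theta)\cdot(U^{k-2}f)(x+2\theta).
\]
The factor $\gamma(x)s(x)s(x+\theta)$ is continuous at $x=z_i-2\theta$; call its value $\varepsilon$. Then $P'_{i,k}(\gamma f)=\varepsilon P_{i,k-2}(f)$ and $Q'_{i,k}(\gamma f)=\varepsilon Q_{i,k-2}(f)$, so
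\[
\big(p'_i(\gamma f),q'_i(\gamma f)\big)=\varepsilon\big(a^{-2}p_i(f),a^2q_i(f)\big).
\]
Multiplication by $\gamma$ is a bijection of $\cF_z$, and this proves the lemma in the linear case.

In the symplectic case, $\tau_i$ is the above move for the index $i$, followed by the inverse of the move for the index $i^*$. The latter changes the pairs $(p_j,q_j)$ with $j\le m$ only by signs. It is implemented by multiplication by
\[
\sgn\sin\pi(x-z_{i^*}-2\theta)\cdot\sgn\sin\pi(x-z_{i^*}-\theta)=(R\gamma)(x).
\]
The product $\gamma\cdot R\gamma$ is even, so multiplication by it maps $\cE_z$ onto $\cE_{\tau_iz}$.
\end{proof}

\subsection{Continuity at generic points}
Let $z^0\in T$ be generic, and let $f\in\cE_{z^0}$ have range $K$. For $z\in T$ close to $z^0$, the points of the set
\[
B_z:=\{z_i+k\theta: 1\le i\le n,\ |k|\le K\}\subset\R/\Z
\]
are distinct and are in the same cyclic order as for $z^0$. Let $f^z$ be the function obtained from $f$ by moving each point $z^0_i+k\theta$ of $B_{z^0}$ to $z_i+k\theta$, and keeping the values on the complementary arcs. If $z$ is generic, then $f^z\in\cE_z$. Note that $s_z$ is obtained from $s_{z^0}$ in the same way.

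\begin{lemma}\label{continuity}
Let $z^0\in T$ be generic, and choose $f_1,\dots,f_{2r}\in\cE_{z^0}$ whose images form a basis of $\Lambda_{z^0}$. For generic $z\in T$ close to $z^0$, define a linear map $\Phi(z)$ of $\R^{2r}$ by
\[
\Phi(z)\,v_{z^0}(f_b)=v_z(f_b^z),\qquad b=1,\dots,2r.
\]
Then $\Phi(z)\to e$ as $z\to z^0$. For all generic $z$ in some neighborhood of $z^0$ one has $\Phi(z)\in G_0$ and $\Lambda_z=\Phi(z)\Lambda_{z^0}$.
\end{lemma}

\begin{proof}
Let $K$ be a common range of the $f_b$. By \eqref{iterate}, a given coefficient $P_{i,k}(f_b^z)$ or $Q_{i,k}(f_b^z)$ is determined by the positions of finitely many points $z_i+l\theta$ relative to $B_z$. Since $z^0$ is generic, this coefficient is constant for $z$ near $z^0$. The coefficients are uniformly bounded and satisfy \eqref{support}. Hence $v_z(f_b^z)\to v_{z^0}(f_b)$, that is, $\Phi(z)\to e$.

The integers $\omega\big(v_z(f_b^z),v_z(f_c^z)\big)$ converge to their values at $z^0$, so they are constant near $z^0$. Thus $\Phi(z)$ is symplectic. In the linear case the numbers $\omega\big(Ev_z(f_b^z),v_z(f_c^z)\big)$ are integers too, by \eqref{E}, and so are constant near $z^0$. Writing $\Phi=\Phi(z)$, we get
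\[
\omega(E\Phi\xi,\Phi\xi')=\omega(E\xi,\xi')=\omega(\Phi E\xi,\Phi\xi')\quad\text{for all }\xi,\xi'\in\R^{2r},
\]
so $\Phi$ commutes with $E$. In both cases $\Phi(z)\in G_0$.

By construction $\Phi(z)\Lambda_{z^0}\subset\Lambda_z$. Hence $\covol\Lambda_z\le\covol\Lambda_{z^0}$ for generic $z$ near $z^0$. By Lemma \ref{equivariance} the covolume is invariant under the $\tau_i$, and every orbit comes close to $z^0$. So the inequality holds for all generic $z$. As $z^0$ was an arbitrary generic point, the covolume is constant, and the inclusion is an equality.
\end{proof}

Now fix $z^0$, $f_1,\dots,f_{2r}$ and $K$. Let $W\subset T$ be a small open ball centered at $z^0$. We choose it so that the cyclic order of $B_z$ is constant on $W$, the conclusion of Lemma \ref{continuity} holds on $W$, and the maps $\Phi(z)$ with $z\in W$ generic lie in a compact subset of $G_0$.

\subsection{Crossing a wall}
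Root pairs arise from the discontinuities of $\Phi$ at non-generic points.

\begin{lemma}\label{wall}
For every root $\alpha$ of $G_0$, there are elements $u\in N_\alpha\smallsetminus\{e\}$ arbitrarily close to $e$ with the following property: the closure of $\{\Phi(z): z\in W\text{ generic}\}$ contains two elements $\Phi^+$ and $\Phi^-=u\Phi^+$.
\end{lemma}

\begin{proof}
It is convenient to use the coordinates $p=(p_1,\dots,p_n)$. In the linear case, $G_0$ acts on them by its standard representation. In the symplectic case, \eqref{qp} shows that $p(f)$ is obtained from $v_z(f)$ by a diagonal matrix, which does not depend on $z\in W$. So in both cases there is a faithful representation $\rho:G_0\to\GL_n(\R)$ with
\begin{equation}\label{rho}
p(f_b^z)=\rho\big(\Phi(z)\big)\,p(f_b),
\end{equation}
where the left side is computed at $z$ and $p(f_b)$ at $z^0$. The vectors $p(f_b)$ span $\R^n$. The group $A_0$ acts diagonally, with weights $\chi_1,\dots,\chi_n$, and $\alpha=\chi_i/\chi_j$ for some $i\ne j$. In the symplectic case $\chi_{k^*}=\chi_k^{-1}$ for all $k$.

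Call $(i,j)$ a \textsl{marked pair}. In the symplectic case call $(j^*,i^*)$ a marked pair too; it coincides with $(i,j)$ if $j=i^*$. Note that then $z_{i^*}-z_{j^*}=z_j-z_i$ on $T$. No index is both the first entry of a marked pair and the second entry of a marked pair.

For infinitely many $N>2K$, the wall
\[
\{z\in T: z_j\equiv z_i+N\theta\bmod1\}
\]
meets $W$. Fix such an $N$. If $k\ne l$ and neither $(k,l)$ nor $(l,k)$ is marked, then the linear part of $z_k-z_l$ on $T$ is not proportional to that of $z_j-z_i$. So we can choose a point $w\in W$ on the wall with $w_k-w_l\notin\Z+\Z\theta$ for all such $k,l$. For generic $z$ near $w$, write
\[
z_j\equiv z_i+N\theta+\eta\bmod1,\qquad\text{with $\eta\ne0$ small}.
\]
Let $f=f_b^z$ for some $b$. Call a quantity \textsl{stable} if it takes the same value for all generic $z$ close enough to $w$, whatever the sign of $\eta$.

The discontinuities of $s$ and $f$ lie in $B_z$. By the choice of $w$, the one-sided limits of $s$ and $f$ at a given point $z_k+l\theta$ are therefore stable, except possibly in the following two cases:
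\begin{equation}\label{exceptions}
\begin{aligned}
&k\text{ is the first entry of a marked pair, and }|l-N|\le K;\\
&k\text{ is the second entry of a marked pair, and }|l+N|\le K.
\end{aligned}
\end{equation}
The coefficient $P_{k,l}(f)$ vanishes for $l<-K$. For $l\ge-K$ it involves only the points $z_k+l'\theta$ with $l'$ between $0$ and $l$, so the second exception does not occur. Hence all the $P_{k,l}(f)$ are stable if $k$ is not the first entry of a marked pair. Likewise $P_{i,l}(f)$ is stable for $l\le K$.

Now let $l>K$, and put $\psi=U^{l-N}f$. By \eqref{iterate}, the behavior of $\psi$ at $z_i+N\theta$ is determined by that of $s$ and $f$ at points $z_i+l'\theta$ with $l'>K$. For generic $z$ these points are not in $B_z$, so $\psi$ is continuous at $z_i+N\theta$. Since $U^lf=U^N\psi$, we get
\begin{equation}\label{value}
P_{i,l}(f)=2c\,\psi(z_i+N\theta)=2c\,\psi(z_j-\eta),\qquad c:=s^{(N)}(z_i+).
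\end{equation}
The sign $c$ does not depend on $l$ or $b$. It is stable, since none of the points $w_i+l'\theta$ with $0<l'<N$ is one of $w_1,\dots,w_n$ modulo $1$. The values $\psi(z_j\pm)$ involve only points $z_j+l'\theta$ with $l'>K-N$, so they are stable by \eqref{exceptions}.

For $z$ close to $w$, the function $\psi$ has no discontinuity between $z_j$ and $z_j-\eta$. Indeed, its discontinuities belong to a fixed finite list of the points \eqref{points}, and only $z_j$ and $z_i+N\theta$ among these can tend to $w_j$. So $\psi(z_j-\eta)$ equals $\psi(z_j-)$ if $\eta>0$, and equals $\psi(z_j+)$ if $\eta<0$.

Let the superscripts $\pm$ denote limits as $z\to w$ through generic points with $\pm\eta>0$. By \eqref{value},
\[
P^-_{i,l}(f)-P^+_{i,l}(f)=2c\,J_{z_j}\psi=2c\,P^+_{j,l-N}(f).
\]
The two outer expressions are also equal for $l\le K$, where both vanish. Multiplying by $a^{-l}$, summing, and using dominated convergence, we obtain
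\[
p_i^-(f)=p_i^+(f)+2c\,a^{-N}p_j^+(f).
\]
The same computation applies to the other marked pair, if there is one. All the remaining coordinates satisfy $p_k^-(f)=p_k^+(f)$.

By \eqref{rho} and the choice of $W$, the limits $\Phi^\pm\in G_0$ exist, and $u:=\Phi^-(\Phi^+)^{-1}$ satisfies
\[
\rho(u)=I+2a^{-N}\sum_{(k,l)\text{ marked}}\pm e_{kl},
\]
where the $e_{kl}$ are matrix units. The matrix $\rho(u)-I$ is non-zero and has square zero. So it is the logarithm of the unipotent element $\rho(u)$, and lies in the Lie algebra of $\rho(G_0)$. It has weight $\alpha$ under $A_0$. Hence $u\in N_\alpha\smallsetminus\{e\}$, and $u\to e$ as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
The first assertion is Lemma \ref{lattice}. Let $\Gamma_0$ be the stabilizer of $\Lambda_{z^0}$ in $G_0$, and give $X_0=G_0\Lambda_{z^0}$ the topology of $G_0/\Gamma_0$.

Let $V$ be any compact neighborhood of $\Lambda_{z^0}$ in $X_0$. By Lemma \ref{continuity}, $\Lambda_z\in V$ for all generic $z$ in some neighborhood of $z^0$. Finitely many translates of this neighborhood under the group generated by the $\tau_i$ cover $T$. By Lemma \ref{equivariance}, there is a finite set $C'\subset A_0M$ such that $\Lambda_z\in C'V$ for all generic $z$. In particular all the $\Lambda_z$ lie in $X_0$.

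The set $\bigcup_zM\Lambda_z$ is invariant under the cocompact subgroup of $A_0$ generated by the $d_i$. Hence there is a compact set $C\subset A_0M$ with
\begin{equation}\label{syndetic}
Y_0\subset CV.
\end{equation}
Thus $Y_0$ is compact. Since $V$ was arbitrary, \eqref{syndetic} also shows that the closure of every $A_0M$-orbit in $Y_0$ contains $\Lambda_{z^0}$. The same argument applies to any generic point in place of $z^0$, so each such closure is all of $Y_0$. This proves minimality.

Finally, in the notation of Lemma \ref{wall}, both $y=\Phi^+\Lambda_{z^0}$ and $uy=\Phi^-\Lambda_{z^0}$ are limits of lattices $\Lambda_z$. So $Y_0$ has root pairs.
\end{proof}

\subsection{Completion of the proof}\label{completion}
It remains to identify the group $\Gamma_0$.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{criterion}, it suffices to find a compact $A$-minimal set with root pairs in $G/\Gamma$.

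\smallskip
(a) We use the symplectic case, so that $G_0=G$ and $A_0=A$. Since $\omega$ is integral on $\Lambda_{z^0}$, the normal form for integral alternating forms shows that $\Lambda_{z^0}$ has finite index in $g_0\Z^{2m}$ for some $g_0\in G$. Hence $\Gamma_0$ is commensurable with $g_0\Gamma g_0^{-1}$. Choose a normal subgroup $\Gamma_1\subset\Gamma_0$ of finite index which is contained in $g_0\Gamma g_0^{-1}$. Theorem \ref{family} and Lemma \ref{cover} give a compact $A$-minimal set with root pairs in $G/\Gamma_1$. Its image under the $G$-equivariant map $g\Gamma_1\mapsto gg_0\Gamma$ has the same properties.

\smallskip
(b) We use the linear case, so that $G_0=\GL_n(\R)$. By \eqref{E}, $\Lambda_{z^0}$ is an $\cO$-module of rank $n$, with $a$ acting as $E$. By Proposition \ref{pairing}, the formula $\big((p,q),(p',q')\big)\mapsto p\cdot q'$ defines a skew-Hermitian form on it. This form is non-degenerate, since its trace is $\omega$. Its unitary group is the centralizer of $E$ in the symplectic group of $\Lambda_{z^0}\otimes\Q$. This is a $\Q$-group with real points $G_0$ and integer points $\Gamma_0$. The special unitary group has real points $\SL_n(\R)$, so by \cite{BH}
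\[
\Gamma:=\Gamma_0\cap\SL_n(\R)
\]
is an arithmetic lattice in $G=\SL_n(\R)$.

To see that $\Gamma$ is non-uniform, we check that the form is isotropic. For the constant function $1$, \eqref{swap} gives $c_j(1,1)=0$ for $j\le0$, and then $h(1,1)=0$ by \eqref{skew}. On the other hand $v_{z^0}(1)\ne0$, because $q_1(1)\ge2-2\sum_{k\ge1}a^{-k}>0$.

The scalar matrix $aI_n\in G_0$ acts as $E$, so it belongs to $\Gamma_0$. The determinant of any element of $\Gamma_0\subset\GL_n(\R)$ is a unit of $\cO$, and $a^n$ generates a subgroup of finite index in $\cO^\times$. Hence $\Gamma_1:=a^{\Z}\Gamma$ is a normal subgroup of finite index in $\Gamma_0$. Theorem \ref{family} and Lemma \ref{cover} give a compact $A_0$-minimal set with root pairs in $G_0/\Gamma_1$. This set lies in one of the two connected components of $G_0/\Gamma_1$. After a translation by an element of $M$, we may assume that it lies in
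\[
\GL_n^+(\R)/\Gamma_1\cong(\R_{>0}/a^{\Z})\times G/\Gamma.
\]
Its projection to $G/\Gamma$ is compact, is $A$-minimal, and has root pairs.
\end{proof}

\section{Open questions}\label{open}

\subsection{Other lattices}
The construction produces an invariant symplectic or Hermitian form, and it needs an even number of sign changes. For these reasons it does not reach $\SL_3(\R)$. In particular it does not answer the question of Cassels and Swinnerton-Dyer \cite{CSD} on products of three linear forms. By \cite{AW}, that question amounts to asking whether every compact $A$-minimal set in $\SL_3(\R)/\SL_3(\Z)$ is a single orbit. We also do not know whether the conclusion of Theorem \ref{main} can hold for a uniform lattice.

\subsection{Weak mixing}
The closure of the graph of $z\mapsto M\Lambda_z$ projects to $T$, and by Lemma \ref{continuity} the projection is one-to-one over the set of generic points, which has full measure. So, up to finite covers, our measures are factors of a product of linear flows on two-dimensional tori. In particular they have zero entropy, in agreement with \cite{EL}. This product has one-parameter factors, although the measures have no algebraic ones. Can a measure with property (ii) of Theorem \ref{main} be weakly mixing without being the Haar measure?

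\end{document}
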